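\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\kl}{kl}

\title{No critical slowing down for random-cluster dynamics\\ with $q$ close to $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

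\begin{abstract}
Consider the heat-bath dynamics of the random-cluster model with cluster weight $q$. We prove that there is a universal $q_0>1$ such that, for $1\le q\le q_0$, on every finite graph and for all edge parameters, the model satisfies the logarithmic Sobolev inequality of Bernoulli percolation up to a universal factor. For each fixed $p$, the relaxation time is therefore bounded and the mixing time is logarithmic in the number of edges. In particular, there is no critical slowing down on $\Z^d$, in any dimension and with any boundary conditions. The proof needs no information on the phase transition. It relies on a contraction of the edge covariances under passage to a well-chosen random minor.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The random-cluster dynamics}

Let $G=(V,E)$ be a finite graph with $m$ edges, possibly with loops and multiple edges. Given $q\ge1$ and parameters $p_e\in(0,1)$, the random-cluster measure on $\{0,1\}^E$ is defined by
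\[
\phi(\omega)=\phi_G(\omega)\propto q^{k(\omega)}\prod_{e\in E}p_e^{\omega_e}(1-p_e)^{1-\omega_e}.
\]
Here we identify $\omega$ with its set of open edges, and $k(\omega)$ is the number of clusters of $(V,\omega)$. A boundary condition is an identification of vertices, so boundary conditions are included in this setting. We refer to \cite{Gri06} for background.

In the \emph{heat-bath dynamics} (also called Glauber or Sweeny dynamics \cite{Swe83}), each edge is resampled at rate $1$ from its conditional law given all the other edges. Write $\Var_e$ for the variance under this conditional law. The \emph{relaxation time} $t_{\rm rel}$ is the best constant in
\[
\Var_\phi(f)\le t_{\rm rel}\sum_{e\in E}\phi[\Var_e f],
\]
and the \emph{mixing time} $t_{\rm mix}$ is the time needed to come within total variation distance $1/4$ of $\phi$ from the worst initial state. For $q=1$ the dynamics is dynamical percolation, and $t_{\rm rel}=1$ for every $p$. The question that we study is whether this survives when $q>1$: does the dynamics slow down at the critical point?

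Local dynamics usually do. In a critical box of side $L$ one expects $t_{\rm rel}\approx L^z$, and the argument of Li and Sokal \cite{LS89} bounds $t_{\rm rel}$ from below by the specific heat. For small $q$, however, the specific heat is predicted to stay bounded. The simulations of Deng, Garoni and Sokal \cite{DGS07} indicate that $z=0$ in this regime (for instance when $d=2$ and $q=1.5$).

The known upper bounds are far from this prediction. On $\Z^2$, Blanca and Sinclair \cite{BS17} proved optimal mixing for $p\ne p_c$, while at $p_c$ Gheissari and Lubetzky \cite{GL20} obtained the bound $L^{O(\log L)}$ for $1<q\le4$. On general graphs, polynomial mixing is known for $q=2$ by Guo and Jerrum \cite{GJ18}, with a recent improvement by Feng, Guo and Zhang \cite{FGZ26}. For $q<1$, fast sampling follows from log-concavity \cite{ALOV19}, and for $q>2$ mixing can be exponentially slow \cite{GLP20}. For $1<q<2$, sharp or nearly sharp results are available in special geometries, such as random regular graphs in the uniqueness regime \cite{BG21} or the complete graph with a cluster dynamics \cite{BSZ22}.

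We show that $z=0$ when $q$ is close to $1$, and that this holds on all graphs. Let
\[
\ell(p)=\log\frac1{p(1-p)}.
\]

\begin{theorem}[Absence of critical slowing down]\label{thm:main}
There exist $q_0>1$ and $C<\infty$ such that the following holds for every $q\in[1,q_0]$, every $p\in(0,1)$ and every finite graph with $m\ge2$ edges. If $p_e=p$ for all $e$, then
\[
t_{\rm rel}\le C\ell(p)\qquad\text{and}\qquad \tfrac12\log m-C(p)\le t_{\rm mix}\le C\ell(p)\log\big(\ell(p)m\big),
\]
where $C(p)$ depends only on $p$.
\end{theorem}

Thus, in a box or a torus of $\Z^d$ at $p=p_c(q)$, with arbitrary boundary conditions, the relaxation time is bounded and the mixing time is of order $\log L$. The same $q_0$ works in every dimension.

\begin{remark}
We make no attempt to optimize $q_0$, and our proof does not reach the whole range $1\le q<2$ in which $z=0$ is expected on $\Z^2$. Some restriction on $q$ is necessary. The theorem is false at $q=2$, since the specific heat of the planar Ising model diverges. As the specific heat exponent of the three-dimensional Ising model is believed to be positive, we expect a statement about all graphs to fail already slightly below $2$.
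\end{remark}

\subsection{Functional inequalities}

For $f\ge0$, let $\Ent_\phi(f)=\phi[f\log f]-\phi[f]\log\phi[f]$, and let $\Ent_e$ be the same quantity for the conditional law of $\omega_e$ given the other edges. Theorem~\ref{thm:main} is a consequence of the following inequality.

\begin{theorem}[Logarithmic Sobolev inequality]\label{thm:LSI}
There exist $q_0>1$ and $C<\infty$ such that, for every $q\in[1,q_0]$, every finite graph, all parameters $p_e\in(0,1)$ and every $f:\{0,1\}^E\to\R$,
\[
\Ent_\phi(f^2)\le C\sum_{e\in E}\ell(p_e)\,\phi[\Var_e f].
\]
\end{theorem}

The factor $\ell(p_e)$ is of the right order already for a single edge \cite{DS96}. Applying the theorem to a linear function gives a static result.

\begin{corollary}[Bounded specific heat]\label{cor:heat}
Under the assumptions of Theorem~\ref{thm:LSI}, for every $a\in\R^E$,
\[
\Var_\phi\Big(\sum_e a_e\omega_e\Big)\le C\sum_e a_e^2 .
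\]
\end{corollary}

On $\Z^2$ the thermal exponents have recently been computed, see \cite{Pei26}. Corollary~\ref{cor:heat} is mainly of interest for $d\ge3$.

We call a graph \emph{balanced} if $p_e\in[1/5,4/5]$ for all its edges. Most of the paper is devoted to balanced graphs, for which we prove the following.

\begin{theorem}[Approximate tensorization of entropy]\label{thm:AT}
There exists $q_0>1$ such that, for every $q\in[1,q_0]$, every balanced graph and every $f\ge0$,
\[
\Ent_\phi(f)\le2\sum_{e\in E}\phi[\Ent_e f].
\]
\end{theorem}

\subsection{Organization of the paper}

Section~\ref{sec:sketch} describes the strategy and the earlier ideas on which it draws. Section~\ref{sec:perco} contains an estimate on random minors, which concerns Bernoulli percolation only. In Section~\ref{sec:cov} we use it to bound the edge covariances of the random-cluster model; this bound is the main intermediate result. In Section~\ref{sec:conc} we turn it into a concentration inequality, from which Theorem~\ref{thm:AT} is deduced in Section~\ref{sec:AT}. Section~\ref{sec:general} deals with arbitrary parameters and contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:LSI} and of Corollary~\ref{cor:heat}.

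\paragraph{Convention for the constants.} We write $q=1+\delta$ and always assume that $0\le\delta\le1/5$. The letter $C$ denotes a finite universal constant whose value may change from one occurrence to the next. In particular, it depends neither on the graph nor on $\delta$. Constants that are kept fixed carry an index.

\section{Discussion and sketch of proof}\label{sec:sketch}

\subsection{Sketch of proof}

Suppose that all the $p_e$ equal $1/2$, and let us explain why
\[
\Gamma(G):=\sum_{e\ne f}\Cov(\omega_e,\omega_f)\le C\delta m .
\]
Let $\kappa$ be the largest value of $\Gamma(G)/m$ among all graphs up to a given size. Choose a random set $U$ of edges with density $\eps$, and reveal the states of all the other edges. What remains is the random-cluster model on a minor $H$ with edge set $U$. A pair of edges lies in $U$ with probability $\eps^2$, and the covariance created by the revealed edges is quadratic in $\kappa$. Hence
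\begin{equation}\label{eq:sketch}
\Gamma(G)\le\eps^{-2}\,\E[\Gamma(H)]+C(\eps)\kappa^2m .
\end{equation}
Since $H$ has about $\eps m$ edges, the bound $\Gamma(H)\le\kappa|U|$ loses a factor $1/\eps$. However, edges in different blocks of $H$ are independent, and small blocks contribute only $O(\delta m)$. If the large blocks contain at most $\eta\eps^2m$ edges on average, then \eqref{eq:sketch} gives
\begin{equation}\label{eq:sketch2}
\kappa\le\eta\kappa+C(\eps,\eta)(\delta+\kappa^2).
\end{equation}
For $\eta<1$, this forces $\kappa=O(\delta)$ by continuity in $\delta$.

The order $\eps^2m$ is borderline. Indeed, a typical edge joins two distinct clusters of volume at least $T$ with probability $O(T^{-1/2})$, and clusters of volume $T$ are hardly affected by a change of $p$ smaller than $T^{-1/2}$. The gain comes from the fact that the constant in the first bound involves the proportion of the graph occupied by clusters of volume close to $T$. These proportions sum to $1$ over dyadic values of $T$, so one of them is small. The good scale depends on the graph, but it lies in a universal range, and a gain at a single scale is enough for \eqref{eq:sketch2}.

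To control all linear functions of $\omega$, we run this argument for the covariance between two sets of edges of arbitrary sizes. A second idea enters here. When we reveal edges, we always pick one whose current influence is at most of average size. This makes the accumulated errors summable, however many edges are revealed.

Finally, the covariance bound implies that the conditional probabilities $\phi(\omega_e=1\mid\omega_{E\setminus\{e\}})$ are jointly sub-Gaussian with a constant $O(\delta)$. Because this constant is small, an induction on the number of edges yields Theorem~\ref{thm:AT}.

\subsection{Connections with other works}

\paragraph{The two-arm estimate.} The exploration martingale of Section~\ref{sec:perco}, and its use for counting edges between distinct clusters, are due to Aizenman, Kesten and Newman \cite{AKN87}. The bound $O(T^{-1/2})$ in terms of volumes, proved with a ghost field, is Hutchcroft's two-ghost inequality \cite{Hut20}. The exponent $1/2$ corresponds to the inequality $\nu\ge2/d$ of \cite{CCFS86}, whose strict form is the usual criterion for a bounded specific heat.

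\paragraph{Spectral independence.} Bounds on covariances under all conditionings were introduced as a route to mixing in \cite{ALO20}; see also \cite{CLV21}, and \cite{CE22} for the martingale point of view. The optimal entropy estimates of \cite{CLV21} require interactions of bounded degree. Guo and Pan \cite{GP26} have removed this assumption for pairwise interactions, and shown that the conclusion fails for general measures. The interaction between edges in the random-cluster model is neither local nor pairwise, so we give a direct argument.

\paragraph{Entropy and conditional probabilities.} Proving a functional inequality by conditioning on one coordinate at a time goes back to Lu and Yau \cite{LY93}. Tensorization of entropy under a weak dependence of the single-site conditional laws was studied in \cite{CMT15,Mar19}. The conditions in these papers involve worst-case influences, which are not summable here: any edge can decide whether the endpoints of a distant edge are connected.

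\section{Random minors in Bernoulli percolation}\label{sec:perco}

This section is about independent edges. Let $G$ be balanced and let $(\lambda_e)_{e\in E}$ be independent uniform variables in $[0,1]$. For $|t|\le1/10$, let $\omega^t=\{e:\lambda_e\le p_e+t\}$, and write $\Pb_t$ and $\Eb_t$ for the law of $\omega^t$ and the corresponding expectation.

Let $G_\eps$ be the minor obtained by contracting the edges of $\omega^{-\eps}$ and deleting the edges outside $\omega^{\eps}$. Its vertices are the clusters of $\omega^{-\eps}$. Given $A\subseteq V$, an edge of $G_\eps$ is \emph{relevant for $A$} if it lies on a self-avoiding path of $G_\eps$ between two distinct vertices that both meet $A$.

\begin{proposition}[Few edges are relevant]\label{prop:relevant}
For every $\eta>0$, there exist $\eps_\eta>0$ and $C_\eta<\infty$ with the following property. For every balanced graph $G$ with $m$ edges, there exists $\eps\in[\eps_\eta,1/10]$ such that, for every $A\subseteq V$,
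\[
\E\big[\#\{\text{edges of $G_\eps$ relevant for }A\}\big]\le\eta\eps^2m+C_\eta|A| .
\]
\end{proposition}

We first collect three standard facts. For $K\subseteq V$, let $\vol(K)$ be the sum of the degrees in $G$ of the vertices of $K$. At most $\vol(K)$ edges touch $K$, and $\vol(V)=2m$. Define
\[
h_t(K)=\sum_{e\text{ touching }K}\frac{\omega_e-p_e-t}{(p_e+t)(1-p_e-t)} .
\]
The event that $K$ is a cluster depends only on the edges touching $K$. Hence, for every function $\psi$ of vertex sets,
\begin{equation}\label{eq:score}
\frac{d}{dt}\Eb_t\Big[\sum_{K\text{ cluster}}\psi(K)\Big]=\Eb_t\Big[\sum_{K\text{ cluster}}\psi(K)h_t(K)\Big].
\end{equation}

The cluster $K_x$ of a vertex $x$ can be explored by querying, one at a time, the edges that touch the part already discovered. Along this exploration, the terms of $h_t(K_x)$ are martingale increments bounded by $10$. Stopping after $N$ queries and applying Azuma's inequality, we get
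\begin{equation}\label{eq:moment}
\Eb_t\big[|h_t(K_x)|^r\,\mathbf 1_{\vol(K_x)\le N}\big]\le CN^{r/2},\qquad 1\le r\le8 .
\end{equation}
If we stop as soon as the discovered part has volume larger than $N$, then at most $N$ queries are made.

Finally, consider any adaptive procedure that makes at most $N$ queries. Let $|t|,|t'|\le\eps\le1/10$, and let $L$ be the likelihood ratio of its outcome under $\Pb_{t'}$ with respect to $\Pb_t$. Each query multiplies $L$ by a factor $1+\xi$, where $\xi$ is conditionally centered under $\Pb_t$ and $|\xi|\le20\eps$. Since $(1+\xi)^r\le e^{r\xi}$, Hoeffding's lemma gives
\begin{equation}\label{eq:LR}
\Eb_t[L^r]\le\exp(200r^2\eps^2N),\qquad r\ge1 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:relevant}]
We may assume that $m\ge1$. Let $M\ge1$ and the integer $n\ge5$ be two large parameters, to be chosen at the end in terms of $\eta$. In Step~1 we select an integer $j\in(n,2n]$, and we set
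\[
T=2^j,\qquad \eps=(nT)^{-1/2}.
\]
A set of vertices is \emph{large} if its volume exceeds $T$, and \emph{small} otherwise.

For these parameters, any $[0,1]$-valued variable $Y$ determined by at most $2T$ adaptive queries satisfies
\begin{equation}\label{eq:compare}
\Eb_{t'}[Y]\le C\,\Eb_t[Y]+T^{-2},\qquad |t|,|t'|\le\eps .
\end{equation}
Indeed, \eqref{eq:LR} with $r=n+1$ gives $\Eb_t[L\mathbf 1_{L>b}]\le b^{-n}e^{1600n}$, which is at most $16^{-n}\le T^{-2}$ when $b=16e^{1600}$. Note also that $T^{-2}\le\eps n^{-1/2}$.

Let $e=uv$, and let $K_u,K_v$ be the clusters of $u,v$ in $\omega^{-\eps}$. Let $\mathcal A_e$ be the event that
\begin{itemize}
\item $K_u\ne K_v$;
\item $u$ is connected to $A$ in $\omega^\eps$ by a path avoiding $K_v$;
\item $v$ is connected to $A$ in $\omega^\eps$ by a path avoiding $K_u$.
\end{itemize}
If $e$ is relevant, then $\mathcal A_e$ occurs and $e\in\omega^\eps$. Moreover, $\mathcal A_e$ is the intersection of $\{e\notin\omega^{-\eps}\}$ with an event that does not depend on $\lambda_e$. Since $\Pro[e\in\omega^\eps\mid e\notin\omega^{-\eps}]\le10\eps$,
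\begin{equation}\label{eq:reduction}
\E\big[\#\{\text{relevant edges}\}\big]\le10\eps\sum_e\Pro[\mathcal A_e].
\end{equation}
We bound this sum in three steps.

\medskip
\noindent\textbf{Step 1: Choice of the scale.}

\smallskip
\noindent Let $R$ be the expected number of edges that join two distinct large clusters of $\omega^{-\eps}$. We show that $j$ can be chosen so that
\begin{equation}\label{eq:R}
R\le C\eps m\big(e^{CM}n^{-1/4}+M^{-1/2}\big).
\end{equation}
Let $x$ be an independent random vertex, chosen proportionally to its degree; we include it in $\Pb_t$ and $\Eb_t$. For $k\ge0$, let
\[
D_k=\{2^{k-1}<\vol(K_x)\le2^k\},\qquad a_k=\Pb_0[D_k].
\]
Since $\sum_ka_k=1$, there exists $j\in(n,2n]$ such that $\sum_ka_k2^{-|k-j|/2}\le C/n$. We fix such a $j$, which does not depend on $A$. By H\"older's inequality,
\begin{equation}\label{eq:pigeon}
\sum_ka_k^{3/4}2^{-|k-j|/2}\le Cn^{-3/4}.
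\end{equation}

Consider $F=\sum_{K\text{ cluster}}\min(\vol(K)/T,1)$. Opening an edge never increases $F$, and it decreases $F$ by $1$ when it merges two large clusters. Russo's formula and \eqref{eq:score} therefore give
\[
R\le-\frac{d}{dt}\Eb_t[F]\Big|_{t=-\eps}\le2m\,\Eb_{-\eps}\bigg[\frac{|h_{-\eps}(K_x)|}{\max(T,\vol(K_x))}\bigg].
\]
We split the last expectation according to the events $D_k$. By \eqref{eq:moment}, the indices with $2^k>M\eps^{-2}$ contribute at most $C\sum2^{-k/2}\le C\eps M^{-1/2}$. For the other indices, H\"older's inequality and \eqref{eq:LR} with $r=7$ give $\Pb_{-\eps}[D_k]\le e^{CM}a_k^{6/7}$. Then, by \eqref{eq:moment} with $r=8$,
\[
\Eb_{-\eps}\big[|h_{-\eps}(K_x)|\mathbf 1_{D_k}\big]\le C2^{k/2}\,\Pb_{-\eps}[D_k]^{7/8}\le Ce^{CM}2^{k/2}a_k^{3/4}.
\]
These indices thus contribute at most $Ce^{CM}T^{-1/2}\sum_ka_k^{3/4}2^{-|k-j|/2}$. Since $T^{-1/2}=\eps n^{1/2}$, the bound \eqref{eq:R} follows from \eqref{eq:pigeon}.

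\medskip
\noindent\textbf{Step 2: One of the two clusters is large.}

\smallskip
\noindent Condition on $K_v$, and suppose that it is large and does not contain $u$. The labels of the edges inside $V\setminus K_v$ are still independent and uniform. In the graph induced on $V\setminus K_v$, consider the event that the cluster of $u$ is large or meets $A$. It is determined by at most $T$ queries, and on $\mathcal A_e$ it holds for $\omega^\eps$. For $\omega^{-\eps}$, the cluster in question is $K_u$. Hence, by \eqref{eq:compare},
\[
\Pro[\mathcal A_e,\ K_v\text{ large}]\le C\,\Pro\big[K_v\text{ large},\ K_u\ne K_v,\ K_u\text{ is large or meets }A\big]+T^{-2}.
\]
At most $T|A|$ edges touch a small cluster that meets $A$. Summing over the edges and their two orientations, we obtain
\begin{equation}\label{eq:step2}
\sum_e\Pro[\mathcal A_e,\ K_u\text{ or }K_v\text{ large}]\le C\big(R+T|A|+mT^{-2}\big).
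\end{equation}

\medskip
\noindent\textbf{Step 3: Both clusters are small.}

\smallskip
\noindent The edges for which one of the two small clusters meets $A$ contribute at most $T|A|$. Let $\mathcal A'_e$ be the event that $\mathcal A_e$ occurs and that $K_u,K_v$ are small and disjoint from $A$. Write $J(K,K')$ for the number of edges between two disjoint sets $K$ and $K'$.

Condition on $(K_u,K_v)=(K,K')$. Let $W$ be the set of vertices connected to $A$ in $\omega^\eps$ inside $V\setminus(K\cup K')$. On $\mathcal A'_e$, the configuration $\omega^\eps$ contains an edge between $K$ and $W$ and an edge between $K'$ and $W$. Given $W$, such edges belong to $\omega^\eps$ independently, each with probability at most $10\eps$. The conditional probability of $\mathcal A_e'$ is therefore at most
\[
Y(K,K')=\min\big(1,\ 100\eps^2\,\E[J(K,W)J(K',W)]\big).
\]
Set $Y=0$ unless the two clusters are distinct, small and disjoint from $A$. Then $Y$ is determined by at most $2T$ queries, so \eqref{eq:compare} allows us to sample the two clusters under $\Pb_\eps$ instead of $\Pb_{-\eps}$. Under $\Pb_\eps$, given these clusters, the set $W_A$ of all vertices connected to $A$ has the law of $W$. Hence
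\begin{equation}\label{eq:step3a}
\sum_e\Pro[\mathcal A'_e]\le C\eps^2\,\Eb_\eps\Big[\sum_{\{K,K'\}}J(K,K')J(K,W_A)J(K',W_A)\Big]+mT^{-2},
\end{equation}
where the sum runs over pairs of distinct small clusters disjoint from $A$.

Let $B$ be obtained from $A$ by adding each vertex $y$ independently with probability $1-e^{-\deg(y)/T}$. Two given small clusters that avoid $A$ also avoid $B$ with probability at least $e^{-2}$, and $W_B\supseteq W_A$. So the expectation in \eqref{eq:step3a} is at most $e^2\Sigma$, where
\[
\Sigma=\Eb_\eps\Big[\sum_{\{K,K'\}}J(K,K')X(K)X(K')\Big],\qquad X(K)=J(K,W_B).
\]
The sum now runs over all pairs of distinct clusters disjoint from $B$, and the expectation includes $B$.

Given $B$ and $W_B$, the configuration in the graph $G'$ induced on $V\setminus W_B$ is a Bernoulli percolation, whose clusters are exactly those that avoid $B$. Let $h'$ be the function $h_\eps$ computed in $G'$. Merging two clusters $K,K'$ of $G'$ increases $\sum_KX(K)^2$ by $2X(K)X(K')$. By Russo's formula and \eqref{eq:score}, both applied in $G'$,
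\[
2\Sigma\le\Eb_\eps\Big[\sum_{K\cap B=\emptyset}X(K)^2h'(K)\Big].
\]
All the edges between $K$ and $W_B$ are closed, so $X(K)\le h'(K)-h_\eps(K)$. It follows that
\[
\Sigma\le Cm\,\Eb_\eps\bigg[\frac{|h_\eps(K_x)|^3+|h'(K_x)|^3}{\vol(K_x)}\,\mathbf 1_{K_x\cap B=\emptyset}\bigg].
\]
The bound \eqref{eq:moment} applies to $h_\eps$, and also to $h'$ conditionally on $(B,W_B)$. Moreover, $\Pb_\eps[D_k,\ K_x\cap B=\emptyset]\le e^{-2^{k-1}/T}$. The Cauchy--Schwarz inequality on each $D_k$ gives
\[
\Sigma\le Cm\sum_{k\ge0}2^{k/2}e^{-2^{k-2}/T}\le Cm\sqrt T .
\]
Since $\eps\sqrt T=n^{-1/2}$, we conclude that $\sum_e\Pro[\mathcal A'_e]\le C\eps mn^{-1/2}$.

\medskip
Combining this with \eqref{eq:reduction}, \eqref{eq:R} and \eqref{eq:step2}, the expected number of relevant edges is at most
\[
C\eps^2m\big(e^{CM}n^{-1/4}+M^{-1/2}\big)+CT|A|.
\]
We choose $M$ large, and then $n$ large, so that the first term is at most $\eta\eps^2m$. As $T\le4^n$, the proposition holds with $\eps_\eta=(n4^n)^{-1/2}$ and $C_\eta=C4^n$.
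\end{proof}

\section{Contraction of the covariances}\label{sec:cov}

We now return to the random-cluster model. Let $\pi_e(\omega)=\phi(\omega_e=1\mid\omega_{E\setminus\{e\}})$. This equals $p_e$ if the endpoints of $e$ are connected without using $e$, and $p_e/(p_e+q(1-p_e))$ otherwise. We use the following classical properties, see \cite[Chapter 3]{Gri06}.
\begin{itemize}
\item[\textbf{(P1)}] The function $\pi_e$ is non-decreasing and takes values in $[p_e-\delta/4,p_e]$. In a balanced graph, it follows that $\pi_e\in[3/20,4/5]$ and $\Var(\omega_e)\ge1/8$.
\item[\textbf{(P2)}] Given the states of the edges of a set $R$, the other edges have law $\phi_H$, where $H$ is obtained by contracting the open edges of $R$ and deleting the closed ones. We say that $H$ is obtained by \emph{revealing} $R$.
\item[\textbf{(P3)}] For $e\ne f$, we have $0\le\Cov(\omega_e,\omega_f)=\Cov(\pi_e,\omega_f)\le\delta$, by the FKG inequality and (P1).
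\item[\textbf{(P4)}] Two edges are in the same \emph{block} if they are equal or lie on a common cycle. Distinct blocks are independent, because $|V|-k(\omega)$ is additive over blocks.
\end{itemize}

For disjoint sets of edges $S$ and $S'$, let
\[
\Gamma_G(S,S')=\sum_{e\in S,\,f\in S'}\Cov_{\phi_G}(\omega_e,\omega_f).
\]
For $s,s'>0$, define
\[
\Phi(s,s')=\sqrt{ss'}\;w\big(\log(s'/s)\big),\qquad w(x)=(1+|x|/4)^{-2},
\]
and let $\Phi=0$ if $ss'=0$. The following is the central estimate of the paper.

\begin{proposition}[Covariance bound]\label{prop:cov}
There exist $\delta_0>0$ and $C<\infty$ such that, for every $\delta\le\delta_0$, every balanced graph $G$ and all disjoint $S,S'\subseteq E$,
\[
\Gamma_G(S,S')\le C\delta\,\Phi(|S|,|S'|).
\]
\end{proposition}

The function $\Phi$ is symmetric and $\Phi(s,s)=s$. Since $|(\log w)'|\le1/2$,
\begin{equation}\label{eq:Phi}
\Phi(s,s')\text{ is non-decreasing in }s',\qquad\Phi(s,s')/s'\text{ is non-increasing in }s'.
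\end{equation}
We also note that, for every $x\in\R$ and $s\ge1$,
\begin{equation}\label{eq:w}
w(x/2)\le4w(x),\qquad\sum_{N\ge1}\frac{w(\log(N/s))}{N}\le C .
\end{equation}

Fix an integer $m_0\ge2$. Until the end of the section, all graphs are balanced and have at most $m_0$ edges; this class is closed under taking minors. Let $\kappa=\kappa(\delta)$ be the smallest constant such that
\[
\Gamma_G(S,S')\le\kappa\,\Phi(|S|,|S'|)
\]
for all such graphs and all disjoint $S,S'$. Up to isolated vertices there are finitely many graphs, and the parameters range over a compact set. Hence $\kappa$ is continuous in $\delta$, and $\kappa(0)=0$. No constant below depends on $m_0$.

Our first lemma says that revealing edges has a second-order effect.

\begin{lemma}\label{lem:reveal}
Let $S,S',R$ be disjoint sets of edges, and let $H$ be obtained from $G$ by revealing $R$. Then
\[
\Gamma_G(S,S')\le\E[\Gamma_H(S,S')]+C\kappa^2\Phi(|S|,|S'|).
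\]
\end{lemma}

\begin{proof}
Let $s=|S|$ and $s'=|S'|$, which we may assume to be positive. The law of $H$ does not depend on the order in which the edges of $R$ are revealed, and we choose this order adaptively. Suppose that $N$ edges of $R$ remain, and let $H'$ be the current minor. By the definition of $\kappa$, the sum over these edges $g$ of
\[
\frac{\Gamma_{H'}(S,\{g\})}{\Phi(s,N)}+\frac{\Gamma_{H'}(S',\{g\})}{\Phi(s',N)}
\]
is at most $2\kappa$. We reveal an edge for which this quantity is at most $2\kappa/N$. By the law of total covariance, this decreases the expected value of $\Gamma(S,S')$ by
\[
\frac{\Gamma_{H'}(S,\{g\})\,\Gamma_{H'}(S',\{g\})}{\Var_{\phi_{H'}}(\omega_g)}\le8\kappa^2\sqrt{ss'}\;\frac{w(\log(N/s))\,w(\log(N/s'))}{N}.
\]
Since $\max(|x|,|y|)\ge|x-y|/2$, the first part of \eqref{eq:w} gives $w(x)w(y)\le4w(x-y)(w(x)+w(y))$. We conclude by summing over $N$ and using the second part of \eqref{eq:w}.
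\end{proof}

The second lemma transfers Proposition~\ref{prop:relevant} to the random-cluster model.

\begin{lemma}\label{lem:blocks}
Let $\eta>0$, $\delta\le\eps_\eta/2$ and $F\subseteq E$. There exists $\eps\in[\eps_\eta,1/10]$ with the following property. Let $U$ contain each edge of $F$ independently with probability $\eps$, and let $H$ be obtained by revealing $F\setminus U$. Then, for every $Z$ with $E\setminus F\subseteq Z\subseteq E$, the expected number of edges of $U\setminus Z$ whose block in $H$ meets $Z$ is at most
\[
\eta\eps^2|F|+2C_\eta|Z|.
\]
\end{lemma}

\begin{proof}
Take the $\eps$ given by Proposition~\ref{prop:relevant} for the graph $(V,F)$, and let $A$ be the set of endpoints of the edges of $Z$.

Sampling $\omega\sim\phi_G$ edge by edge and using (P1), we get $\xi^-\subseteq\omega\subseteq\xi^+$, where the pairs $(\xi^-_e,\xi^+_e)$ are independent and have means $p_e-\delta/4$ and $p_e$. An edge $e\in F$ belongs to $\xi^-\setminus U$ with probability $(1-\eps)(p_e-\delta/4)\ge p_e-\eps$, and to $\xi^+\cup U$ with probability at most $p_e+\eps$. After thinning the first set and sprinkling the second one, we obtain a coupling in which, on $F$,
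\[
\omega^{-\eps}\subseteq\omega\setminus U\subseteq\omega\cup U\subseteq\omega^\eps .
\]
Then $H$ is a minor of the graph $\widehat H$ obtained from $G$ by contracting $\omega^{-\eps}$ and deleting $F\setminus\omega^\eps$.

Suppose that $e\in U\setminus Z$ lies on a cycle of $H$ that meets $Z$. This cycle extends to a cycle of $\widehat H$. Its maximal arc that contains $e$ and no edge of $Z$ is a self-avoiding path made of edges of $F$, and the ends of this path are two distinct vertices meeting $A$. So $e$ is relevant for $A$, and Proposition~\ref{prop:relevant} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
We show that there are universal constants $\delta_1>0$ and $C_0$ such that, for $\delta\le\delta_1$ and disjoint non-empty sets $S,S'$ of sizes $s\le s'$,
\begin{equation}\label{eq:contraction}
\Gamma_G(S,S')\le\Big(\frac\kappa2+C_0(\delta+\kappa^2)\Big)\Phi(s,s').
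\end{equation}
By Lemma~\ref{lem:reveal} with $R=E\setminus(S\cup S')$, it is enough to treat the case $E=S\cup S'$. We distinguish two cases, according to the ratio $s'/s$. In each of them $\eta$ is a universal constant, and hence so are $\eps_\eta$ and $C_\eta$.

\medskip
\noindent\textbf{Step 1: Sets of very different sizes.}

\smallskip
\noindent Let $\eta=2^{-9}$, and apply Lemma~\ref{lem:blocks} with $F=S'$ and $Z=S$. Let $U_*$ be the set of edges of $U$ whose block in $H$ meets $S$, and set $s''=2\eta\eps^2s'$. Since $\eps\ge\eps_\eta$, there is a universal $r_0\ge1$ such that $s'\ge r_0s$ implies
\[
\E|U_*|\le s''\qquad\text{and}\qquad s''/s\ge\sqrt{s'/s}.
\]
Assume that $s'\ge r_0s$. By \eqref{eq:Phi}, we have $\Phi(s,y)\le(1+y/s'')\Phi(s,s'')$ for all $y\ge0$. Together with \eqref{eq:w}, this gives
\[
\E\big[\Phi(s,|U_*|)\big]\le2\Phi(s,s'')\le8\sqrt{2\eta}\,\eps\,\Phi(s,s')=\frac\eps2\Phi(s,s').
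\]
By (P4), $\Gamma_H(S,U)=\Gamma_H(S,U_*)\le\kappa\Phi(s,|U_*|)$. Applying Lemma~\ref{lem:reveal} conditionally on $U$, we obtain
\[
\Gamma_G(S,S')=\frac1\eps\E\big[\Gamma_G(S,U)\big]\le\frac1\eps\Big(\E\big[\Gamma_H(S,U)\big]+C\kappa^2\Phi(s,s')\Big)\le\Big(\frac\kappa2+C\kappa^2\Big)\Phi(s,s').
\]

\medskip
\noindent\textbf{Step 2: Sets of comparable sizes.}

\smallskip
\noindent Assume now that $s'\le r_0s$, so that
\[
m=s+s'\le(1+r_0)s\le(1+r_0)\Phi(s,s').
\]
Let $\eta=1/(4(1+r_0))$, and apply Lemma~\ref{lem:blocks} with $F=E$. Let $Z$ be an independent random set that contains each edge independently with probability $\rho=\eta\eps_\eta^2/(2C_\eta+1)$. Let $U_*$ be the union of the blocks of $H$ that meet $Z$. Then
\[
\E|U_*|\le\eta\eps^2m+(2C_\eta+1)\rho m\le2\eta\eps^2m .
\]
We decompose $\Gamma_H(S\cap U,S'\cap U)$ over the blocks of $H$, using (P4). The blocks inside $U_*$ contribute at most $\kappa\Phi(|U_*|,|U_*|)=\kappa|U_*|$ in total. A block with $b$ edges contributes at most $\delta b^2$ by (P3), and it avoids $Z$ with probability $(1-\rho)^b\le1/(\rho b)$. Therefore,
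\[
\E\big[\Gamma_H(S\cap U,S'\cap U)\big]\le2\eta\eps^2\kappa m+\delta m/\rho .
\]
Using Lemma~\ref{lem:reveal} as in Step~1, we get
\[
\Gamma_G(S,S')=\frac1{\eps^2}\E\big[\Gamma_G(S\cap U,S'\cap U)\big]\le2\eta\kappa m+C(\delta+\kappa^2)\Phi(s,s').
\]
Since $2\eta m\le\Phi(s,s')/2$, the proof of \eqref{eq:contraction} is complete.

\medskip
\noindent\textbf{Step 3: Continuity in $\delta$.}

\smallskip
\noindent By \eqref{eq:contraction}, we have $\kappa\le2C_0(\delta+\kappa^2)$ for $\delta\le\delta_1$. Let $\delta_0=\min(\delta_1,1/(32C_0^2))$. For $\delta\le\delta_0$,
\[
\kappa\le\frac1{4C_0}\quad\implies\quad\kappa\le4C_0\delta\le\frac1{8C_0}.
\]
Since $\kappa$ is continuous and vanishes at $0$, it follows that $\kappa\le4C_0\delta$ on $[0,\delta_0]$. This holds for every $m_0$, which proves the proposition.
\end{proof}

\section{Concentration of the conditional probabilities}\label{sec:conc}

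In this section, $G$ is balanced and $\delta\le\delta_0$. We write $\|a\|$ for the Euclidean norm of $a\in\R^E$.

\begin{proposition}\label{prop:conc}
For every $a\in\R^E$,
\[
\log\phi\Big[\exp\sum_ea_e\big(\pi_e-\phi[\pi_e]\big)\Big]\le C\delta\|a\|^2 .
\]
\end{proposition}

We will compare $\sum a_e\pi_e$ with $X=\sum a_e\omega_e$. Let
\[
\psi_r(x)=\log(1-r+re^x)-rx
\]
be the centered log-Laplace transform of a Bernoulli variable with mean $r$. We have $\psi_r(0)=\psi_r'(0)=0$ and $0\le\psi_r''\le1/4$. Moreover, $\psi_r''(x)$ is a Lipschitz function of $r\in[3/20,4/5]$, uniformly in $x$. Hence, for $r,r'$ in this interval,
\begin{equation}\label{eq:psi}
\psi_r(x+\theta)\le\psi_r(x)+|x\theta|+\theta^2,\qquad|\psi_r(x)-\psi_{r'}(x)|\le C|r-r'|x^2 .
\end{equation}
We first show that $X$ is almost as concentrated as under the product measure.

\begin{lemma}\label{lem:linear}
For every $a\in\R^E$,
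\[
\log\phi\big[e^{X-\phi[X]}\big]\le\sum_e\psi_{p_e}(a_e)+C\delta\|a\|^2 .
\]
\end{lemma}

\begin{proof}
We reveal all the edges in an adaptive order. Suppose that the current minor $H$ has edge set $E_N$, with $|E_N|=N$. For $S\subseteq E_N$, colour the edges of $E_N$ red or blue uniformly at random, and apply Proposition~\ref{prop:cov} to the red edges of $S$ and the blue edges of $E_N$. Averaging over the colouring gives
\[
\sum_{e\in S}\ \sum_{g\in E_N\setminus\{e\}}\Cov_{\phi_H}(\omega_e,\omega_g)\le C\delta\,\Phi(|S|,N).
\]
Let $a_1^*\ge\dots\ge a_m^*$ be the numbers $|a_e|$, $e\in E$, in decreasing order. We apply the last bound to $S=\{e\in E_N:|a_e|>y\}$ and integrate over $y>0$. By \eqref{eq:Phi},
\[
\sum_{g\in E_N}\ \sum_{e\in E_N\setminus\{g\}}|a_e|\Cov_{\phi_H}(\omega_e,\omega_g)\le C\delta\sum_ia_i^*\big(\Phi(i,N)-\Phi(i-1,N)\big)\le C\delta\sum_ia_i^*\frac{\Phi(i,N)}{i}.
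\]
So there is an edge $g\in E_N$ for which the inner sum on the left is at most $C\delta\gamma_N$, where
\[
\gamma_N=\sum_ia_i^*\,\frac{w(\log(N/i))}{\sqrt{iN}} .
\]
This is the edge that we reveal next. The numbers $\gamma_N$ are deterministic, and by the Cauchy--Schwarz inequality and \eqref{eq:w},
\begin{equation}\label{eq:gamma}
\sum_N\gamma_N^2\le\sum_N\Big(\sum_i\frac{w(\log(N/i))}{i}\Big)\Big(\sum_i(a_i^*)^2\frac{w(\log(N/i))}{N}\Big)\le C\|a\|^2 .
\end{equation}

When $g$ is revealed, the conditional expectation of $X$ changes by $(\omega_g-r)(a_g+\theta)$, where $r=\phi_H[\omega_g]$ and
\[
\theta=\frac1{r(1-r)}\sum_{e\in E_N\setminus\{g\}}a_e\Cov_{\phi_H}(\omega_e,\omega_g).
\]
We have $|r-p_g|\le\delta$ and $|\theta|\le C\delta\gamma_N$. By \eqref{eq:psi}, the conditional log-Laplace transform of this increment satisfies
\[
\psi_r(a_g+\theta)\le\psi_{p_g}(a_g)+C\delta\big(a_g^2+\gamma_N^2\big).
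\]
Each edge is revealed exactly once. By \eqref{eq:gamma}, the sum of these transforms is therefore surely at most $\sum_e\psi_{p_e}(a_e)+C\delta\|a\|^2$. The lemma follows by considering the associated exponential martingale.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
By the Cauchy--Schwarz inequality, we may assume that all the $a_e$ have the same sign. The functions $e^{a_e\omega_e}$ and $1-\pi_e+\pi_ee^{a_e}$, $e\in E$, are then positive and all monotone in the same direction. Let $F$ be any product of such functions. Given $\omega_{E\setminus\{e\}}$, both $F$ and $e^{a_e\omega_e}$ are monotone functions of the single bit $\omega_e$, so they are positively correlated. Hence
\[
\phi\big[e^{a_e\omega_e}F\big]\ge\phi\big[(1-\pi_e+\pi_ee^{a_e})F\big].
\]
Replacing the factors of $e^X$ one at a time, and then using (P1) and \eqref{eq:psi}, we obtain
\[
\phi[e^X]\ge\phi\Big[\exp\sum_e\big(a_e\pi_e+\psi_{\pi_e}(a_e)\big)\Big]\ge\exp\Big(\sum_e\psi_{p_e}(a_e)-C\delta\|a\|^2\Big)\,\phi\Big[\exp\sum_ea_e\pi_e\Big].
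\]
Since $\phi[X]=\sum_ea_e\phi[\pi_e]$, the proposition follows from Lemma~\ref{lem:linear}, the terms $\psi_{p_e}(a_e)$ cancelling.
\end{proof}

\section{Tensorization of entropy}\label{sec:AT}

We are ready to prove Theorem~\ref{thm:AT}. Let $\kl(x,y)$ be the relative entropy of the Bernoulli law with mean $x$ with respect to the one with mean $y$. We have
\[
\kl(x,z)=\kl(x,y)+\kl(y,z)+(x-y)\log\frac{y(1-z)}{z(1-y)} .
\]
Together with Pinsker's inequality, this shows that for $x\in[0,1]$ and $y,z\in[3/20,4/5]$,
\begin{equation}\label{eq:kl}
\kl(x,z)\le\kl(x,y)+C(y-z)^2+C|y-z|\sqrt{\kl(x,y)} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:AT}]
We argue by induction on $m$, the case $m=0$ being trivial. Let $m\ge1$. By homogeneity we may assume that $\phi[f]=1$. Define the probability measure $\nu=f\phi$, and set
\[
\mathsf H=\Ent_\phi(f),\qquad\mathsf D_e=\phi[\Ent_ef],\qquad\mathsf D=\sum_e\mathsf D_e,
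\]
\[
x_e=\nu[\omega_e],\qquad y_e=\nu[\pi_e],\qquad z_e=\phi[\pi_e]=\phi[\omega_e].
\]
Suppose for a contradiction that $\mathsf H>2\mathsf D$.

Condition on $\omega_e$. By (P2), the induction hypothesis applies to both conditional measures, so the chain rule for entropy gives
\[
\mathsf H\le\kl(x_e,z_e)+2(\mathsf D-\mathsf D_e).
\]
We sum over $e$ and use $2(m-1)\mathsf D\le(m-1)\mathsf H$. This yields
\begin{equation}\label{eq:marginals}
\mathsf H\le\sum_e\kl(x_e,z_e).
\end{equation}

We now bound the right-hand side. First, by the joint convexity of $\kl$,
\[
\mathsf D_e=\nu\Big[\kl\big(\nu(\omega_e=1\mid\omega_{E\setminus\{e\}}),\,\pi_e\big)\Big]\ge\kl(x_e,y_e).
\]
Second, the variational formula for entropy and Proposition~\ref{prop:conc} give, for every $a\in\R^E$,
\[
\sum_ea_e(y_e-z_e)\le\mathsf H+C\delta\|a\|^2 .
\]
Optimizing over $a$, we get $\sum_e(y_e-z_e)^2\le C\delta\mathsf H$. Inserting these two bounds and \eqref{eq:kl} into \eqref{eq:marginals}, we obtain
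\[
\mathsf H\le\mathsf D+C\delta\mathsf H+C\sqrt{\delta\,\mathsf H\,\mathsf D}\le\Big(\frac12+C\sqrt\delta\Big)\mathsf H .
\]
Since $\mathsf H>0$, this is impossible when $\delta$ is below a universal constant.
\end{proof}

\section{Arbitrary parameters and mixing times}\label{sec:general}

We fix $q_0\le6/5$ as in Theorem~\ref{thm:AT}. To pass from balanced graphs to general ones, we use the series and parallel laws \cite[Section 3.8]{Gri06}. In terms of the odds $v=p/(1-p)$, they read as follows.
\begin{itemize}
\item A bundle of $n$ parallel edges with odds $v'$, declared open when at least one of its edges is open, acts as a single edge with odds $v$ given by $1+v=(1+v')^n$.
\item A path of $n$ edges with odds $v'$, declared open when all its edges are open, acts as a single edge with odds $v$ given by $1+q/v=(1+q/v')^n$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:LSI}]
A Bernoulli law with mean in $[3/20,4/5]$ satisfies $\Ent(f^2)\le C\Var(f)$, see \cite{DS96}. For balanced graphs, Theorem~\ref{thm:AT} therefore gives
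\begin{equation}\label{eq:balancedLSI}
\Ent_\phi(f^2)\le C\sum_e\phi[\Var_ef].
\end{equation}

Now let $G$ be arbitrary, and let $v_e=p_e/(1-p_e)$. We keep the edges with $v_e\in[1/4,4]$ and set $n_e=1$ for them. If $v_e>4$, we replace $e$ by a bundle of $n_e$ edges, where $n_e$ is the least integer with $5^{n_e}\ge1+v_e$. If $v_e<1/4$, we replace $e$ by a path of $n_e$ edges, where $n_e$ is the least integer with $(1+4q)^{n_e}\ge1+q/v_e$. Since $2^2\le5$ and $(1+q)^2\le1+4q$, the odds $v'$ prescribed by the two laws lie in $[1,4]$ and $[1/4,1]$ respectively. The new graph $\widetilde G$ is thus balanced, and $n_e\le C\ell(p_e)$ for every $e$.

The natural projection $\widetilde\omega\mapsto\omega$ sends $\widetilde\phi=\phi_{\widetilde G}$ to $\phi$. Set $\widetilde f(\widetilde\omega)=f(\omega)$, and let $\nabla_ef$ be the difference between the values of $f$ with $e$ open and with $e$ closed. Let $e'$ be an edge of the bundle that replaces $e$. If $e'$ is closed and $\nabla_{e'}\widetilde f\ne0$, then $\omega_e=0$ and $\nabla_{e'}\widetilde f=\nabla_ef$. Since $\pi_e\ge1/2$ in this case,
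\[
\widetilde\phi[\Var_{e'}\widetilde f]\le\widetilde\phi\big[\mathbf 1_{\widetilde\omega_{e'}=0}(\nabla_{e'}\widetilde f)^2\big]\le\phi\big[(1-\pi_e)(\nabla_ef)^2\big]\le2\phi[\Var_ef].
\]
The same bound holds for an edge of a path, after exchanging open and closed. For an edge that was kept, $\widetilde\phi[\Var_e\widetilde f]=\phi[\Var_ef]$. The theorem follows by applying \eqref{eq:balancedLSI} to $\widetilde f$.
\end{proof}

Applying Theorem~\ref{thm:LSI} to $1+\theta f$ and letting $\theta\to0$ gives the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\Var_\phi(f)\le C\sum_e\ell(p_e)\,\phi[\Var_ef].
\end{equation}
Corollary~\ref{cor:heat} follows, since $\pi_e(1-\pi_e)\le q\,p_e(1-p_e)$ and $p(1-p)\ell(p)$ is bounded.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound on $t_{\rm rel}$ is \eqref{eq:poincare}. For a reversible chain, a logarithmic Sobolev inequality with constant $\alpha$ implies that the relative entropy with respect to equilibrium decays at least as fast as $e^{-t/\alpha}$ \cite{DS96}. Here $\alpha\le C\ell(p)$. Every configuration has probability at least $(p(1-p)/q)^m$, so the initial relative entropy is at most $C\ell(p)m$. Pinsker's inequality gives the upper bound on $t_{\rm mix}$.

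For the lower bound, we use the usual monotone coupling of the chain $\omega^+(t)$ started with all edges open and a stationary chain $\omega(t)\subseteq\omega^+(t)$. The difference $|\omega^+(t)|-|\omega(t)|$ is at least the number of edges that are closed in $\omega(0)$ and have not been updated by time $t$. By (P1), this number stochastically dominates a binomial variable with parameters $m$ and $(1-p)e^{-t}$. For $t=\frac12\log m-C(p)\ge0$, its mean is $(1-p)e^{C(p)}\sqrt m$. On the other hand, $|\omega(t)|$ has variance at most $Cm$ by Corollary~\ref{cor:heat}. If $C(p)$ is large enough, Chebyshev's inequality shows that the laws of $|\omega^+(t)|$ and $|\omega(t)|$ are at total variation distance at least $1/2$.
\end{proof}

\end{document}
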